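\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\td}{td}

\begin{document}

\title[Riemann--Roch coefficients of singular symplectic varieties]
{Positivity of Riemann--Roch coefficients of singular symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a complex projective symplectic variety of dimension $2n$ in the sense of Beauville \cite{Bea}. Thus $X$ is normal, and its smooth locus $U$ carries a holomorphic symplectic form $\sigma$ which extends to every resolution. Basic examples are the moduli spaces $M(2,0,c)$ of sheaves on a K3 surface with a generic polarization. O'Grady asked whether these have a symplectic desingularization for even $c\ge 6$. Kiem \cite{Kie} showed that many of them do not, and Choy--Kiem \cite{CK} and Kaledin--Lehn--Sorger \cite{KLS} showed that none does.

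The hope behind that question was to find new hyperk\"ahler manifolds. Smooth examples now appear to be very scarce: see \cite{FWZ}, and the classification for $b_2\ge5$ outlined in \cite{EM}. Singular examples are plentiful, and like $M(2,0,c)$ they can have non-quotient singularities which no crepant modification removes (see for instance \cite{DKPW}). One therefore wants to know which numerical laws of hyperk\"ahler geometry hold without a desingularization.

One of the strongest such laws is due to Jiang \cite{Jia}: the Riemann--Roch polynomial of a hyperk\"ahler manifold has positive coefficients. This had been studied in low dimensions by Cao and Jiang \cite{CJ}. The proof uses Chern classes, Rozansky--Witten theory and the Hodge--Riemann relations. Parts of that machinery extend to orbifolds \cite{BS}, but on a general symplectic variety even the Chern classes of the tangent sheaf are not available.

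\begin{question}\label{q}
Are the Riemann--Roch coefficients of a symplectic variety non-negative, whatever its singularities?
\end{question}

We show that they are. The result holds for Weil divisors too, where it also controls the periodic terms that come from the singularities.

\begin{theorem}\label{main}
Let $X$ be a projective symplectic variety of dimension $2n$, and let $D$ be an ample $\qq$-Cartier Weil divisor of Cartier index $m$. Then
\begin{equation}\label{eq:main}
\chi(X,\cO_X(kD))=\sum_{j=0}^n\ \sum_{\zeta^m=1}a_{j,\zeta}\,\zeta^k k^{2j}
\qquad (k\in\mathbb Z),
\end{equation}
where all the coefficients $a_{j,\zeta}$ are real and non-negative. In particular, the Hilbert polynomial of every ample line bundle on $X$ has non-negative coefficients.
\end{theorem}

There is no assumption on the singularities, on $b_2(X)$, or on irreducibility. Recall that $X$ is \emph{primitive} if $H^1(\cO_X)=0$ and $\sigma$ spans $H^0(U,\Omega^2_U)$. In that case there is a polynomial $P_X$ with $\chi(L)=P_X(q_X(L))$ for all line bundles $L$, where $q_X$ is the Beauville--Bogomolov--Fujiki form (\cite{BL} \S5).

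\begin{corollary}\label{cor}
\begin{enumerate}
\item If $X$ is primitive, then $P_X$ has non-negative coefficients, and $h^0(\cO_X(D))\le P_X(q_X(D))$ for every ample $\qq$-Cartier Weil divisor $D$.
\item For any $X$ and any nef and big line bundle $L$,
\begin{equation}\label{eq:h0}
h^0(X,L)\ \ge\ \chi(\cO_X)+\frac{L^{2n}}{(2n)!}.
\end{equation}
\end{enumerate}
\end{corollary}

For $X=A/\pm1$, with $A$ an abelian variety of dimension $2n$, the Lefschetz formula gives $\chi(L^k)=2^{2n-1}+k^{2n}L^{2n}/(2n)!$. So \eqref{eq:h0} is sharp, and ``non-negative'' cannot be replaced by ``positive'' in Theorem \ref{main}.

The second theorem says that the smooth locus and the singular locus each contribute with the right sign. Let $\omega$ be the singular Ricci-flat metric in the class $2\pi c_1(D)$, and let $\td_i$ be its Todd forms on $U$.

\begin{theorem}\label{CW}
For $0\le j\le n$ the form $\td_{2n-2j}\wedge\,\omega^{2j}$ is pointwise non-negative and integrable on $U$, and
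$$\frac1{(2j)!}\int_U\td_{2n-2j}\wedge\Bigl(\frac{\omega}{2\pi}\Bigr)^{2j}\ \le\ a_{j,1}.$$
If $n\ge2$ and equality holds in \eqref{eq:h0} for an ample $L$, then the corresponding metric is flat.
\end{theorem}

The proof avoids characteristic classes. Following Bismut's approach to the index theorem \cite{Bis}, we write the Euler characteristic as an integral over Brownian loops in $U$. A loop with holonomy $g$ contributes the supertrace of $g$ on $(0,*)$-forms. Since $g$ is unitary and symplectic, this supertrace is
$$\det(1-g)=\prod_{i=1}^n(2-2\cos\alpha_i)\ \ge\ 0 .$$
The sign is right for every loop, however close to the singular set it passes. So we never have to compute what a singularity contributes.

To be precise, let $\Box_k$ be the Friedrichs extension of the Dolbeault Laplacian on compactly supported $(0,*)$-forms on $U$ with values in $\cO_U(kD)$. Say that a function of $k\in\mathbb Z_{\ge0}$ is \emph{of positive type} if it is a non-negative linear combination of the functions $\zeta^kk^{2j}$, with $\zeta$ a root of unity and $0\le j\le n$. Both theorems follow from the next statement.

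\begin{proposition}\label{prop}
\begin{enumerate}
\item For $k\ge0$ and $t>0$ the operator $e^{-t\Box_k}$ is of trace class, and $\Str(e^{-t\Box_k})=\chi(X,\cO_X(kD))$.
\item Let $f\ge0$ be a bounded continuous function on $U$ such that the limit
$$\Phi_f(k)=\lim_{t\to0}\Str(f\,e^{-t\Box_k})$$
exists for every $k\ge0$. Then $\Phi_f$ is of positive type.
\end{enumerate}
\end{proposition}

Part (1) needs an argument because $U$ is incomplete. Brownian motion sees the Friedrichs extension, while sheaf cohomology is computed by the maximal $\db$-complex, and we must show that the two agree. Section \ref{prelim} collects the known results that we use. We prove the proposition in sections \ref{part1} and \ref{part2}, and the statements above in section \ref{final}.

\section{Preliminaries}\label{prelim}

Put $N=2n$ and, until section \ref{final}, $L=\cO_U(D)$. Fix $r\ge1$ such that $rD$ is a very ample Cartier divisor. A basis $\bs=(s_0,\dots,s_M)$ of $H^0(X,\cO_X(rD))$ embeds $X$ in $\pp^M$. Let $\theta=i\partial\db\log|z|^2$ be the Fubini--Study form. Choose forms $G_i$ of one degree $d$ whose common zero set in $X$ is $X-U$, and set
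$$\psi=\log\frac{\sum_i|G_i(z)|^2}{|z|^{2d}}.$$
This function is smooth on $U$, and the sets $\{\psi\ge -s\}$ are compact and exhaust $U$. After scaling the $G_i$ we may assume $\psi\le0$.

\begin{theorem}\label{metric}
There is a smooth Hermitian metric on $L$ whose curvature $\omega=i\Theta(L)$ is a Ricci-flat K\"ahler metric of finite volume on $U$, with the following properties for some constants $C>0$ and $p_0>2$.
\begin{enumerate}
\item $C^{-1}\le|\bs|\le C$. In particular $\omega=\frac1r(\theta-i\partial\db\log|\bs|^2)$ has bounded local potentials on $X$.
\item $\omega\ge C^{-1}e^{C\psi}\theta$.
\item The form $\sigma$ is parallel.
\item $\|v\|_{L^{p_0}}\le C(\|\nabla v\|_{L^2}+\|v\|_{L^2})$ for all $v\in C_c^\infty(U)$.
\end{enumerate}
\end{theorem}

The existence and (1) are due to Eyssidieux, Guedj and Zeriahi \cite{EGZ}; their theorem applies because $X$ has canonical singularities and trivial canonical class. Part (2) comes from the Yau--Tsuji Laplacian estimate by which they prove smoothness on $U$ (\cite{EGZ} \S3). That estimate bounds $\omega$ above by $Ce^{-C\psi}$ times a K\"ahler form on a resolution, and the Monge--Amp\`ere equation turns this into the lower bound. Part (3) is the Bochner principle of \cite{GGK}. Part (4) is the Sobolev inequality of Guo, Phong, Song and Sturm \cite{GPSS}.

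We write $\Delta=\operatorname{div}\operatorname{grad}$. Let $F$ be a Hermitian bundle on $U$ with a unitary connection $\nabla=\nabla'+\nabla''$, split into types $(1,0)$ and $(0,1)$. Let $W_0(F)$ be the completion of $C_c^\infty(U,F)$ in the norm $\|u\|+\|\nabla u\|$, where $\|\cdot\|$ is the $L^2$ norm. Let $H_F$ be the Friedrichs extension of $\frac12\nabla^*\nabla$. Its domain consists of the $u\in W_0(F)$ with $\nabla^*\nabla u\in L^2$.

Since $\omega$ is Ricci-flat and $i\Theta(L^k)=k\omega$, the Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
\Box_k=H_F+k(q-n)\qquad\text{on }F=\Lambda^{0,q}\otimes L^k .
\end{equation}
The parallel form $\sigma^n$ identifies $(0,q)$-forms with $(N,q)$-forms.

As a Zariski open subset of a projective manifold, $U$ carries a complete K\"ahler metric $\omega'$. We need three standard facts about $(N,q)$-forms $u$ with values in a Hermitian holomorphic line bundle of curvature $\Theta$ (see \cite{Dem}).
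\begin{itemize}
\item[(D1)] The density $|u|^2dV$ decreases when the K\"ahler metric increases.
\item[(D2)] For a complete K\"ahler metric, the Hilbert adjoint of $\db$ is the formal adjoint with its maximal domain. If moreover $i\Theta\ge0$ and $u,\db u,\db^*u\in L^2$, then
$$\|\nabla''u\|^2\le\|\db u\|^2+\|\db^*u\|^2 .$$
\item[(D3)] Suppose that the manifold admits some complete K\"ahler metric, and that $i\Theta\ge\omega$ for a possibly incomplete K\"ahler metric $\omega$. Then for $q\ge1$ every $\db$-closed $u\in L^2(\omega)$ is $\db$ of a form in $L^2(\omega)$.
\end{itemize}
The inequality in (D2) is the Bochner--Kodaira--Nakano inequality. Indeed, the Hodge star $*u$ has type $(N-q,0)$, so $|D'^*u|=|\db(*u)|=|\nabla''u|$. The curvature of the K\"ahler metric does not enter.

Finally, let $B_t$ be Brownian motion on $(U,\omega)$, with generator $\frac12\Delta$, lifetime $\mathfrak e$ and transition density $p_t(x,y)$. By Theorem \ref{metric} (4) and \cite{Dav} \S2.4, there is $b>0$ such that
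\begin{equation}\label{heat}
p_t(x,y)\le Ct^{-b}\qquad(0<t\le1).
\end{equation}
Let $\Gamma_t:F_{B_t}\to F_{B_0}$ be stochastic parallel transport backwards along the path. We have the covariant Feynman--Kac formula
\begin{equation}\label{FK}
(e^{-tH_F}u)(x)=\mathbb E_x\bigl[\Gamma_t\,u(B_t);\ t<\mathfrak e\bigr].
\end{equation}
It requires no completeness, being the limit of the formulas for the Dirichlet problems on an exhaustion (\cite{DT} Appendix B).

By \eqref{heat} and \eqref{FK}, $e^{-tH_F}$ has a bounded kernel. As $U$ has finite volume, $e^{-tH_F}$ is Hilbert--Schmidt for every $t>0$, hence of trace class, and every eigensection of $H_F$ is bounded.

\section{Proof of Proposition \ref{prop} (1)}\label{part1}

We first construct cut-off functions whose Laplacians are small in $L\log L$. This is where we use that $X-U$ has codimension at least two.

\begin{lemma}\label{cutoff}
There are $\eta_s\in C_c^\infty(U)$ with $0\le\eta_s\le1$ and $\eta_s=1$ on $\{\psi\ge-2s\}$, such that as $s\to\infty$,
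$$\int_U|\nabla\eta_s|^2\to0\qquad\text{and}\qquad
\int_U|\Delta\eta_s|\log(1+|\Delta\eta_s|)\to0 .$$
\end{lemma}

\begin{proof}
Let $\pi:X'\to X$ be a resolution which is an isomorphism over $U$, and on which the $G_i$ generate the ideal of a divisor $E$. The form $\beta=i\partial\db\psi+d\cdot\theta$ extends from $U$ to a smooth semipositive form on $X'$, of class $d[\theta]-2\pi[E]$.

Since $\omega$ has bounded potentials, the Bedford--Taylor measures $\beta\wedge\omega^{N-1}$ and $\theta\wedge\omega^{N-1}$ on $X'$ put no mass on $X'-U$, and their total masses are the intersection numbers. Moreover $E\cdot(\pi^*D)^{N-1}=0$, because $\dim\pi(E)\le N-2$. Hence
\begin{equation}\label{noflux}
\Delta\psi\in L^1(U),\qquad\int_U\Delta\psi=0 .
\end{equation}

Put $\epsilon(s)=\int_{\{\psi\le-s\}}|\Delta\psi|$, which tends to $0$. Choose a smooth non-decreasing function $\kappa$ which is $0$ on $(-\infty,-4s]$ and $1$ on $[-s,\infty)$, with $\kappa'\ge1/(4s)$ on $[-3s,-2s]$. Then $\kappa(\psi)$ has compact support. Integration by parts and \eqref{noflux} give
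$$\int_U\kappa'(\psi)|\nabla\psi|^2=-\int_U\kappa(\psi)\Delta\psi
=\int_U(1-\kappa(\psi))\Delta\psi\le\epsilon(s).$$
So $\int_{\{-3s\le\psi\le-2s\}}|\nabla\psi|^2\le4s\,\epsilon(s)$.

Fix a smooth non-decreasing function $\eta$ which is $0$ on $(-\infty,-3]$ and $1$ on $[-2,\infty)$, and put $\eta_s=\eta(\psi/s)$ for $s\ge1$. Then
$$\Delta\eta_s=s^{-1}\eta'(\psi/s)\,\Delta\psi+s^{-2}\eta''(\psi/s)\,|\nabla\psi|^2,$$
and therefore
$$\int_U|\nabla\eta_s|^2+\int_U|\Delta\eta_s|\le C\epsilon(s)/s .$$
The forms $\beta$ and $i\partial\psi\wedge\db\psi$ are at most $Ce^{-\psi}\theta$. Thus Theorem \ref{metric} (2) gives $|\Delta\eta_s|\le Ce^{Cs}$, so that $\log(1+|\Delta\eta_s|)\le Cs$. The second integral in the lemma is therefore at most $C\epsilon(s)$.
\end{proof}

The next lemma is the key analytic step. It says that control of $\nabla''u$ is enough to put $u$ in the Friedrichs domain.

\begin{lemma}\label{reg}
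Let $F$ be a Hermitian bundle on $U$ with a unitary connection. Let $u$ be a smooth section such that $u$, $\nabla''u$ and $\nabla^*\nabla u$ are in $L^2$. Then $u$ belongs to the domain of $H_F$. In particular $\nabla u\in L^2$.
\end{lemma}

\begin{proof}
Put $A=|\nabla'u|$, $B=|\nabla''u|$ and $R=2|u|\,|\nabla^*\nabla u|$. Since $\partial|u|^2=\langle\nabla'u,u\rangle+\langle u,\nabla''u\rangle$, we have
$$\bigl|\nabla|u|^2\bigr|^2=2\bigl|\partial|u|^2\bigr|^2\le2|u|^2(A+B)^2,
\qquad \Delta|u|^2\ge2A^2+2B^2-R .$$
For $\delta>0$ put $h=1+\delta|u|^2$. Then
\begin{align*}
\delta^{-1}\Delta\log h
&\ge\frac{2A^2+2B^2}{h}-\frac{2(h-1)(A+B)^2}{h^2}-R\\
&=\frac{2(A+B)^2}{h^2}-\frac{4AB}{h}-R
\ \ge\ \frac{|\nabla u|^2}{h^2}-4B^2-R,
\end{align*}
where the last step uses $4AB/h\le(A+B)^2/h^2+4B^2$. Multiply by $\eta_s$ and integrate:
\begin{equation}\label{cacc}
\int_U\eta_s\frac{|\nabla u|^2}{h^2}\le
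\delta^{-1}\int_U(\log h)\,\Delta\eta_s+\int_U(4B^2+R).
\end{equation}
Young's inequality $xy\le e^x+y\log(1+y)$, valid for $x,y\ge0$, gives
$$\int_U(\log h)\,|\Delta\eta_s|\le
\int_{\{\psi\le-2s\}}h+\int_U|\Delta\eta_s|\log(1+|\Delta\eta_s|).$$
The right side tends to $0$, by Lemma \ref{cutoff} and because $h\in L^1$. In \eqref{cacc}, let $s\to\infty$ and then $\delta\to0$. Fatou's lemma shows that $\nabla u\in L^2$.

By dominated convergence, the bounded sections $u_\delta=h^{-1/2}u$ tend to $u$ in the norm of $W_0(F)$ as $\delta\to0$. For fixed $\delta$, the sections $\eta_su_\delta$ tend to $u_\delta$ in that norm, since $\|\nabla\eta_s\|\to0$. Hence $u\in W_0(F)$.
\end{proof}

\begin{lemma}\label{lip}
The derivative $\nabla\bs$ is bounded on $U$, and $\theta\le C\omega$.
\end{lemma}

\begin{proof}
Let $s$ be one of the $s_i$. It is bounded and holomorphic, and $\nabla^*\nabla s=Nr\,s$. By Lemma \ref{reg}, the section $v=\nabla's$ of $F=\Omega^1_U\otimes L^r$ is in $L^2$.

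In a unitary frame, $\nabla_{\bar j}\nabla_is=-r\delta_{ij}s$. Thus $\nabla''v$ is bounded and $\nabla''^*\nabla''v=rv$. As $\omega$ is Ricci-flat, $\nabla^*\nabla=2\nabla''^*\nabla''+Nr$ on $F$, so $\nabla^*\nabla v=(N+2)r\,v$. By Lemma \ref{reg} again, $v$ is an eigensection of $H_F$, and therefore it is bounded.

Finally, $\theta\le C|\nabla\bs|^2|\bs|^{-2}\omega$, and $|\bs|$ is bounded below.
\end{proof}

The inequality $\theta\le C\omega$ is already known, by a different method \cite{CCHSTT}.

Now let $\db_{\max}$ be the operator $\db$ on $L^k$-valued $(N,*)$-forms, with domain $\{u\in L^2:\db u\in L^2\}$. Let $\Box_{\max}=\db_{\max}\db_{\max}^*+\db_{\max}^*\db_{\max}$ be its self-adjoint Laplacian. We study it through Demailly's approximation by complete metrics, which is used in a similar way in \cite{Fuj} and \cite{Ber}.

\begin{lemma}\label{same}
For $k\ge0$ we have $\Box_{\max}=\Box_k$.
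\end{lemma}

\begin{proof}
Let $w$ be a smooth compactly supported $(N,q)$-form with values in $L^k$. The metric $\omega_\varepsilon=\omega+\varepsilon\omega'$ is complete. We mark its norms and operators with $\varepsilon$, keeping the metric on $L$ fixed. Put $u_\varepsilon=(1+\Box_\varepsilon)^{-1}w$. By the spectral theorem, (D2) and (D1), each of
\begin{equation}\label{six}
u_\varepsilon,\quad \db u_\varepsilon,\quad \db^*_\varepsilon u_\varepsilon,\quad
\db\db^*_\varepsilon u_\varepsilon,\quad \db^*_\varepsilon\db u_\varepsilon,\quad
\nabla''_\varepsilon u_\varepsilon
\end{equation}
has $\varepsilon$-norm at most $\|w\|_\varepsilon\le\|w\|$.

On compact sets $\omega_\varepsilon\to\omega$ smoothly. So along a sequence $\varepsilon\to0$, the forms $u_\varepsilon$ converge weakly in $L^2_{\rm loc}$ to some $u$, and each expression in \eqref{six} converges weakly in $L^2_{\rm loc}$ to the same formal expression in $u$ and $\omega$. All these limits lie in $L^2(\omega)$, by lower semicontinuity. We have $u+\db\db^*u+\db^*\db u=w$ as distributions, so $u$ is smooth. By the Weitzenb\"ock formula $\nabla^*\nabla u\in L^2$. Lemma \ref{reg} now shows that $u$ lies in the domain of $\Box_k$, so $u=(1+\Box_k)^{-1}w$.

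We claim that $u$ also lies in the domain of $\Box_{\max}$. Let $\alpha$ be an $(N,q-1)$-form in the domain of $\db_{\max}$. By (D1), $\alpha$ and $\db\alpha$ are in $L^2(\omega_\varepsilon)$, so
$$\langle u_\varepsilon,\db\alpha\rangle_\varepsilon
=\langle\db^*_\varepsilon u_\varepsilon,\alpha\rangle_\varepsilon .$$
By (D1) again, the $\varepsilon$-norms of $\alpha$ and $\db\alpha$ outside a large compact set are small, uniformly in $\varepsilon$. We may therefore pass to the limit and obtain $\langle u,\db\alpha\rangle=\langle\db^*u,\alpha\rangle$. Thus $u$ is in the domain of $\db^*_{\max}$. The same argument, applied to $\db u_\varepsilon$, shows that $\db u$ is in the domain of $\db^*_{\max}$. Since $\db u$ and $\db\db^*u$ are in $L^2$, the claim follows.

Hence the bounded operators $(1+\Box_{\max})^{-1}$ and $(1+\Box_k)^{-1}$ agree on a dense subspace, and so they are equal.
\end{proof}

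The last lemma is proved in the usual way; compare \cite{PS} for the Fubini--Study metric.

\begin{lemma}\label{coh}
For $k\ge0$ the cohomology of $\db_{\max}$ is $H^*(X,\cO_X(kD))$.
\end{lemma}

\begin{proof}
For $V\subset X$ open, let $\mathcal L^q(V)$ be the space of $L^k$-valued $(N,q)$-forms $u$ on $V\cap U$ such that $u$ and $\db u$ are square integrable near every point of $V$. By Lemma \ref{lip}, smooth functions on $\pp^M$ have bounded gradient on $U$. So the sheaves $\mathcal L^q$ are fine. Their global sections form the complex $\db_{\max}$.

Let $V$ be the intersection of $X$ with a small coordinate ball in $\pp^M$. The sum of $\omega'$ and a complete K\"ahler metric on the ball is complete on $V\cap U$. Write $\omega=i\partial\db\varphi$ there, with $\varphi$ bounded. Multiplying the metric of $L^k$ by $e^{-\varphi}$ leaves the $L^2$ spaces unchanged and makes the curvature $(k+1)\omega$. By (D3), the complex $\mathcal L^\bullet$ is exact in positive degrees.

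Its kernel in degree $0$ consists of the holomorphic sections of $K_U\otimes L^k\cong L^k$ which are locally square integrable on $X$. By normality, the holomorphic sections of $L^k$ on $V\cap U$ are exactly the sections of $\cO_X(kD)$ on $V$. Each of them is locally bounded on $V$, because its $r$-th power is so by Theorem \ref{metric} (1). As the volume is finite, the kernel is all of $\cO_X(kD)$. Thus $\mathcal L^\bullet$ is a fine resolution of this sheaf.
\end{proof}

By \eqref{weitz} and the end of section \ref{prelim}, $e^{-t\Box_k}$ is of trace class, so $\Box_k$ has discrete spectrum. By Lemma \ref{same}, its kernel is the cohomology of $\db_{\max}$, and each of its other eigenspaces is an exact complex under $\db_{\max}$. Lemma \ref{coh} now gives $\Str(e^{-t\Box_k})=\chi(X,\cO_X(kD))$, which is Proposition \ref{prop} (1).

\section{Proof of Proposition \ref{prop} (2)}\label{part2}

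Fix $0<t\le1$ and put $\tau=t/2$. For $x,y\in U$, let $\mathcal G_{x,y}$ be the compact set of pairs $\gamma$ consisting of a unitary map $T_yU\to T_xU$ which preserves $\sigma$, and a unitary map $L_y\to L_x$. Such a pair induces a unitary map $\gamma_F:F_y\to F_x$ for each $F=\Lambda^{0,q}\otimes L^k$. By Theorem \ref{metric} (3), parallel transport takes its values in these sets.

Start Brownian motion from the volume measure, and consider the law of $(B_0,B_\tau,\Gamma_\tau)$ on the event $\{\tau<\mathfrak e\}$. We disintegrate it as
$$p_\tau(x,y)\,dx\,dy\;\nu_{x,y}(d\gamma),$$
where $\nu_{x,y}$ is a probability measure on $\mathcal G_{x,y}$. By \eqref{FK}, the kernel of $e^{-\tau H_F}$ is
$$K(x,y)=p_\tau(x,y)\int\gamma_F\,\nu_{x,y}(d\gamma).$$
Two paths with the same endpoints make a loop. Accordingly we introduce the finite positive measure
$$\mu_t=p_\tau(x,y)^2\,dx\,dy\;\nu_{x,y}(d\gamma)\,\nu_{x,y}(d\gamma').$$
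It does not depend on $k$ or $q$. Since $e^{-tH_F}=e^{-\tau H_F}(e^{-\tau H_F})^*$, we have
\begin{equation}\label{trace}
\Tr(fe^{-tH_F})=\iint f(x)\tr\bigl(K(x,y)K(x,y)^*\bigr)\,dx\,dy
=\int f(x)\tr(\gamma_F\gamma_F'^{-1})\,d\mu_t .
\end{equation}

Write $\gamma\gamma'^{-1}=(g,z)$, where $g$ is an automorphism of $T_xU$ and $z\in U(1)$. As $g$ is unitary and symplectic, its eigenvalues have the form $e^{\pm i\alpha_1},\dots,e^{\pm i\alpha_n}$. Put
$$\lambda_i=2-2\cos\alpha_i\in[0,4],\qquad Y_t(k)=2\cosh(tk)-2 .$$
Then
$$\sum_{q=0}^{2n}(-1)^qe^{tk(n-q)}\tr(g\,|\,\Lambda^{0,q})
=e^{ntk}\det(1-e^{-tk}g)=\prod_{i=1}^n\bigl(Y_t(k)+\lambda_i\bigr).$$
Together with \eqref{weitz} and \eqref{trace}, this gives the exact formula
\begin{equation}\label{loop}
\Str(fe^{-t\Box_k})=\int f(x)\,z^k\prod_{i=1}^n\bigl(Y_t(k)+\lambda_i\bigr)\,d\mu_t .
\end{equation}
Every factor here is non-negative except the phase $z^k$. The total mass of $\mu_t$ diverges as $t\to0$, but the phase is close to an $r$-th root of unity outside a set whose mass tends to zero.

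\begin{lemma}\label{phase}
The measure $\mu_t\bigl(\{|z^r-1|>t^{1/4}\}\bigr)$ tends to $0$ as $t\to0$.
\end{lemma}

\begin{proof}
The pairs $\gamma$ and $\gamma'$ act on $\bs(y)\in(L^r_y)^{\oplus(M+1)}$, and
$$|z^r-1|\,|\bs(y)|=|\gamma\bs(y)-\gamma'\bs(y)|
\le|\gamma\bs(y)-\bs(x)|+|\gamma'\bs(y)-\bs(x)| .$$
Recall that $|\bs|$ is bounded below. Estimating one factor $p_\tau$ in $\mu_t$ by \eqref{heat}, we get for every $p\ge2$
\begin{equation}\label{moment}
\int|z^r-1|^p\,d\mu_t\le C_p\,t^{-b}\int_U
\mathbb E_x\bigl[\,|\Gamma_\tau\bs(B_\tau)-\bs(x)|^p;\ \tau<\mathfrak e\,\bigr]\,dx .
\end{equation}

By It\^o's formula, up to the lifetime, $\Gamma_\tau\bs(B_\tau)-\bs(x)$ is the sum of a continuous local martingale and a drift. The quadratic variation of the former is $\int_0^\tau|\nabla\bs|^2(B_v)\,dv$, and the latter is $-\frac12\int_0^\tau\Gamma_v(\nabla^*\nabla\bs)(B_v)\,dv$. Both are bounded by $C\tau$, by Lemma \ref{lip} and the equation $\nabla^*\nabla\bs=Nr\,\bs$.

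Apply the Burkholder--Davis--Gundy inequality to the process stopped on leaving a compact set, and let that set exhaust $U$. This shows that the expectation in \eqref{moment} is at most $C_p\,t^{p/2}$. By Markov's inequality, the measure in the lemma is at most $C_p\,t^{p/4-b}$. Now take $p>4b$.
\end{proof}

Let $\mu'_t$ be the restriction of $\mu_t$ to $\{|z^r-1|\le t^{1/4}\}$, and let $e_i(\lambda)\ge0$ be the elementary symmetric functions of $\lambda_1,\dots,\lambda_n$. Define positive measures on $U(1)$ by pushing forward along $z$:
$$\rho_{j,t}=z_*\bigl(t^{2j}f(x)\,e_{n-j}(\lambda)\,\mu'_t\bigr)\qquad(0\le j\le n).$$
For fixed $k$, the integrand in \eqref{loop} is bounded independently of $t\le1$. Hence Lemma \ref{phase} gives
\begin{equation}\label{expand}
\Str(fe^{-t\Box_k})=\sum_{j=0}^n\Bigl(\frac{Y_t(k)}{t^2}\Bigr)^{j}
\int_{U(1)}z^k\,d\rho_{j,t}+o(1)\qquad(t\to0).
\end{equation}

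First take $k=r$. We have $Y_t(r)/t^2\ge r^2\ge1$, and for small $t$ we have $\operatorname{Re}z^r\ge\frac12$ on the support of $\rho_{j,t}$. The left side of \eqref{expand} converges by assumption. Taking real parts, we see that the total masses of all the $\rho_{j,t}$ remain bounded as $t\to0$.

Choose a sequence $t\to0$ along which each $\rho_{j,t}$ converges weakly to a positive measure $\rho_j$. This limit is supported on $\{z^r=1\}$. Since $Y_t(k)/t^2\to k^2$, formula \eqref{expand} gives, for every $k\ge0$,
$$\Phi_f(k)=\sum_{j=0}^n\ \sum_{\zeta^r=1}\rho_j(\{\zeta\})\,\zeta^kk^{2j}.$$
This completes the proof of Proposition \ref{prop}.

\section{Proofs of Theorems \ref{main} and \ref{CW}}\label{final}

The functions $\zeta^kk^i$ on $\mathbb Z_{\ge0}$ are linearly independent, so the coefficients of a function of positive type are uniquely determined.

\begin{proof}[Proof of Theorem \ref{main}]
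By Proposition \ref{prop} with $f=1$, the function $\chi(\cO_X(kD))$ is of positive type for $k\ge0$. Since $mD$ is Cartier, this function is a polynomial on each residue class of $\mathbb Z$ modulo $m$. Hence only $m$-th roots of unity occur, and \eqref{eq:main} holds for all $k\in\mathbb Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Write $P_X(x)=\sum_jc_jx^j$. Taking $k$ divisible by $m$ in \eqref{eq:main} gives $c_j\,q_X(D)^j=\sum_\zeta a_{j,\zeta}$. As $q_X(D)>0$, we get $c_j\ge0$. By Kawamata--Viehweg vanishing,
$$h^0(\cO_X(D))=\chi(\cO_X(D))=\sum_{j,\zeta}a_{j,\zeta}\,\zeta
\le\sum_{j,\zeta}a_{j,\zeta}=P_X(q_X(D)).$$

(2) The coefficient of $k^i$ in $\chi(L^k)$ is a homogeneous polynomial of degree $i$ in the numerical class of $L$ (\cite{Ful} \S18.3). By Theorem \ref{main} it is non-negative on rational ample classes, hence on nef classes. If $L$ is nef and big, then $h^0(L)=\chi(L)$ by Kawamata--Viehweg vanishing. Keeping only the constant and the leading term gives \eqref{eq:h0}.
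\end{proof}

\begin{proof}[Proof of Theorem \ref{CW}]
Let $\varphi\in C_c^\infty(U)$ with $0\le\varphi\le1$. On a compact subset of $U$, the short-time expansion of the heat kernel depends only on the local geometry. So the local index theorem (\cite{BGV} Chapter 4) gives
$$\Phi_\varphi(k)=\sum_{i=0}^{2n}\frac{k^i}{i!}\int_U\varphi\,\td_{2n-i}\wedge
\Bigl(\frac{\omega}{2\pi}\Bigr)^i .$$
By Proposition \ref{prop} (2), the coefficients of this polynomial are non-negative for every such $\varphi$. This proves the pointwise assertion.

By Proposition \ref{prop} (1), the limit $\Phi_{1-\varphi}(k)=\chi(\cO_X(kD))-\Phi_\varphi(k)$ exists as well, so it too is of positive type. Thus the coefficient of $k^{2j}$ in $\Phi_\varphi$ is at most $a_{j,1}$. Letting $\varphi$ increase to $1$ proves the integrability and the inequality.

If $n\ge2$ and equality holds in \eqref{eq:h0} for an ample $L$, then $a_{n-1,1}=0$. Hence $\td_2\wedge\,\omega^{2n-2}$ vanishes identically. For a Ricci-flat K\"ahler metric, this form is a positive constant times $|{\rm Rm}|^2\omega^{2n}$, so the metric is flat.
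\end{proof}

\begin{remark}
For irreducible hyperk\"ahler manifolds Jiang proves strict positivity of all the coefficients. The argument above gives strict positivity only where the corresponding Todd form is not identically zero. We do not know whether all the coefficients of $P_X$ are strictly positive for every irreducible symplectic variety.
\end{remark}

\end{document}
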